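\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\RR}{\mathfrak R}
\newcommand{\Wr}{\mathrm{Wr}}

\begin{document}
\title[Beyond the square-root range]{Improving the Weil bound over prime fields beyond the square-root range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g$ over the prime field $\Fp$, with a map of degree $r\geq2$ to the projective line. The Weil bound improves on the trivial bound $r(p+1)$ for the number of rational points only when $g/r$ is less than about $p^{1/2}$. We show that the exponent $1/2$ can be raised to $2/3$, which is impossible over fields of square order. If the map is tame, and is Galois or has small ramification indices, and if $g=o(rp^{2/3})$, then $X$ has at most $(7/8+o(1))rp$ rational points, uniformly in $r$. For hyperelliptic curves the method shows that the complete quadratic character sum of any polynomial of degree $o(p^{2/3})$, other than a constant times a square, is at most $(1/2+o(1))p$ in absolute value.
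\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\Fp$. Suppose that $\pi:X\to\PP^1$ is a separable map of degree $r\geq2$ defined over $\Fp$. The number $N(X)$ of rational points satisfies the trivial bound and the Weil bound,
$$N(X)\leq r(p+1),\qquad N(X)\leq p+1+2g\sqrt p.$$
The second carries no information once $g/r$ exceeds about $\sqrt p/2$. The most familiar case is the curve $y^2=f(x)$, where $p$ is odd and $f\in\Fp[x]$ has degree $d$ and is not a constant times a square. Writing
$$T(f)=\sum_{a\in\Fp}\left(\frac{f(a)}p\right),$$
one has $|T(f)|\leq(d-1)\sqrt p$, and this is useless for $d>\sqrt p+1$.

Over a field of square order $q$ the threshold is real. The polynomial $x^{\sqrt q}+x$ takes only square values. The Hermitian curve $y^{\sqrt q+1}=x^{\sqrt q}+x$ is a tame cyclic cover of degree $r=\sqrt q+1$, with $g<r\sqrt q/2$ and with $(1-o(1))rq$ points.

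Rojas-Le\'on and Wan \cite{RW} improved the Weil bound by a power of the field size for Artin--Schreier curves over extension fields. Their saving comes from a large group of automorphisms, and they asked for similar improvements for other curves with many automorphisms; see also \cite{RL}. In this paper we go past the range of the Weil bound for covers of the line that need have no automorphisms at all, using instead that the base field is prime. Below, $C$ and all implied constants are absolute.

\begin{thm}\label{main}
Suppose that $\pi$ is tamely ramified, and either that it is Galois or that all its ramification indices are at most $p^{1/3}$. Then
$$N(X)\leq\tfrac78\,rp+C\,r^{3/4}g^{1/4}p^{5/6}.$$
\end{thm}

There is no restriction on the degree $r$ or on the monodromy group. The second term is $o(rp)$ as soon as $g=o(rp^{2/3})$. For double covers we obtain a better constant, and a two-sided estimate.

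\begin{thm}\label{legendre}
Let $p$ be odd, and let $f\in\Fp[x]$ be a polynomial of degree $d$ which is not a constant times a square. Then
$$|T(f)|\leq\tfrac12\,p+C\,d^{1/4}p^{5/6}.$$
\end{thm}

As far as we know, no estimate $|T(f)|\leq(1-c)p$ with $c>0$ fixed was available for arbitrary $f$ once $d/\sqrt p\to\infty$.

To illustrate, a hyperelliptic curve of genus $o(p^{2/3})$ has between $(\frac12-o(1))p$ and $(\frac32+o(1))p$ rational points. In particular, one without rational points has genus $\gg p^{2/3}$. Next, suppose that at least $0.9p$ rational points of the line split completely in a cover as in Theorem \ref{main}. Then $g\gg rp^{2/3}$, so that
$$N(X)/g=O(p^{1/3}).$$
For towers of such covers this improves by a power of $p$ on the Drinfeld--Vl\u adu\c t bound $\sqrt p-1$ \cite{DV}. Finally, if $\alpha$ has degree $d$ over $\Fp$, then the line $\alpha+\Fp$ generates $\mathbb F_{p^d}^\star$ for $2\leq d\leq cp^{2/3}$, with $c>0$ absolute (Corollary \ref{generators}). The Weil bound gives this for $(d-1)^2<p$; see \cite{Ch,Ka,Wa}.

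The proof is elementary, and we now describe it. Let $x$ be the function defining $\pi$, and put $\partial=d/dx$ and $s=x^p-x$. We count in two ways the differential operators
$$\psi\longmapsto\sum_{j<J}\partial^j(qw_j\psi)$$
that annihilate all polynomials $\psi(x)$ of degree less than $m$. Here $q$ is one suitably chosen function on $X$, and the $w_j$ run through a space of lacunary functions. At a ramification point differentiation creates poles, and they can cancel only if the leading coefficient satisfies many linear conditions. This gives an upper bound for the number of such operators. If most points of the fibre $s=0$ are rational, then polar parts along this fibre can be matched using $p$-th powers, and this gives a lower bound. The two bounds conflict when $N(X)$ is close to $rp$.

The lower bound rests on the Artin--Schreier covering $x\mapsto s$. Since $x^p=x+s$, the polynomials of degree at most $A$ in $x^p$ span the same module over the polynomials in $s$ as those of degree at most $A$ in $x$, whose poles are $p$ times smaller. The primality of the field enters because $J$ and $m$ are larger than $\sqrt p$, while the argument needs them to be smaller than the characteristic.

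The strategy owes much to Cochrane's recent proof \cite{Co} that the Paley graph has clique number $O(p^{2/5})$, which improved the square-root bound of Hanson and Petridis \cite{HP}. We take two ideas from it. One is that multiplicities far above $\sqrt p$ are affordable if the auxiliary functions stay in a space that grows slowly under differentiation. The other is that the resulting identity can be excluded by the Wronskian estimate of Guruswami and Kopparty \cite{GK}. Cochrane works with the linear form $a+b$ on a product set and with products of two binomial series. The count of annihilating operators, which handles large conductor and nonabelian covers and tolerates a positive proportion of nonrational points, is specific to this paper. Lacunary auxiliary functions go back to Stepanov \cite{Ste}; compare also \cite{Kop}.

Our results fall short of the expected truth in three ways. First, the saving is a constant factor: we do not prove $T(f)=o(p)$ in any range beyond Weil's, and we prove nothing for additive characters. Second, the exponent $2/3$ is probably not optimal. The only obstruction we know is that $T(f)=p$ can occur with $d=O(p/\log p)$, as one sees by multiplying two irreducible polynomials with the same sequence of Legendre symbols. Third, Theorem \ref{main} concerns curves close to the trivial bound, so it does not improve the Drinfeld--Vl\u adu\c t bound for arbitrary curves.

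{\bf Remarks.} Stepanov's method has been used before to sharpen the Weil bound for hyperelliptic curves over prime fields, by Korobov \cite{Kor}, Stark \cite{Sta} and Mit'kin \cite{Mi}. Those estimates are nontrivial only for $d=O(\sqrt p)$. St\"ohr and Voloch \cite{SV} gave a geometric form of the method, which improves the Weil bound for curves with suitable linear series. Cramer and Xing \cite{CX} obtained improvements for curves of $p$-rank zero by a divisibility argument.

\section{Ramification and lacunary functions}

From now on $\pi$ satisfies the hypotheses of Theorem \ref{main}. We work over $k=\bar{\mathbb F}_p$. Let $K=k(X)$, let $x\in\Fp(X)$ define $\pi$, and let $H$ be the polar divisor of $x$, of degree $r$. Points outside $H$ are called finite, and $\OO$ is the ring of functions regular at all finite points. We write $L(D)$ for Riemann--Roch spaces, and $V(a)=V\cap L(aH)$ for a subspace $V\subseteq K$.

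Let $\Sigma$ be the set of finite ramification points, let $e_Q$ be the ramification index at $Q$, and put
$$\RR=\sum_{Q\in\Sigma}e_QQ,\qquad \kappa=\frac{\deg\RR}r.$$
In the Hurwitz formula $2g-2+2r=\sum_Q(e_Q-1)$, the finite points contribute between $r\kappa/2$ and $r\kappa$, and the others at most $r-1$. Hence
\begin{equation}\label{hurwitz}
2g+r-1\leq r\kappa\leq4g+4r,\qquad \#\Sigma\leq r\kappa/2.
\end{equation}

Let $\partial=d/dx$. Its field of constants is $K^p$. At a finite point $Q$, tameness provides a formal parameter $\tau$ with $\tau^{e_Q}=x-x(Q)$, and
\begin{equation}\label{local}
\partial\tau^i=(i/e_Q)\,\tau^{i-e_Q}.
\end{equation}
Thus $\partial$ lowers the order at $Q\in\Sigma$ by at most $e_Q$, and preserves regularity at the other finite points. The same computation shows that it does not lower the order at points of $H$.

Put $s=x^p-x$, so that $\partial s=-1$. Let $S$ be the set of finite, unramified, $\Fp$-rational points of $X$, regarded also as a reduced divisor. Then
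$$\mathrm{div}(s)=S+E-pH,$$
where $E$ is effective, defined over $\Fp$ and disjoint from $S$. Define $\eta$ by
$$\deg E=\eta rp,\qquad\text{so that}\qquad \#S=(1-\eta)rp.$$
Our aim is a lower bound for $\eta$.

For $u\in K$, let $u^F$ be the pull-back of $u$ by the $k$-linear Frobenius endomorphism of $X$. Then $\partial u^F=0$, and $\phi^F=\phi(x^p)$ for $\phi\in k[x]$. If $u$ is regular at $P\in S$, then $u^F(P)=u(P)$. If $u\in L(D)$ with $D$ defined over $\Fp$, then $u^F\in L(pD)$.

We prove the two theorems together, by fixing a ring $\cA$, an $\cA$-module $M\subseteq\OO$ and two numbers $\rho,\lambda$ in one of the following ways.
\begin{enumerate}
\item[(I)] In general, $\cA=M=\OO$, $\rho=r$ and $\lambda=1/2$.
\item[(II)] If $p$ is odd and $X$ is $y^2=f(x)$ with $f$ square-free and nonconstant, then $\cA=k[x]$, $M=y\,k[x]$, $\rho=1$ and $\lambda=1$. Here $\kappa=\deg f$.
\end{enumerate}
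In both cases $M$ has a $k[x]$-basis $z_1,\ldots,z_\rho$ with $z_i\in L(d_iH)$ and $d_i\geq0$, such that
\begin{equation}\label{basis}
M(a)=\bigoplus_{i=1}^\rho z_i\,k[x]_{\leq a-d_i}\quad\text{for all }a,\qquad\sum_id_i\leq\rho\kappa.
\end{equation}
In case (I) this comes from the splitting $\pi_\star\OO_X\cong\bigoplus\OO_{\PP^1}(-d_i)$, where $\sum d_i=g+r-1$. In case (II) take $z_1=y$. Moreover, for integers $a,n\geq0$,
\begin{equation}\label{dims}
\begin{gathered}
\dim M(a)\leq\rho(a+1),\qquad\dim\cA(a)\geq\rho(a-\kappa),\\
\dim\big(M\cap L(aH-E-n\RR)\big)\geq\rho\big(a-\eta p-(n+1)\kappa\big).
\end{gathered}
\end{equation}
In case (I) the lower bounds follow from Riemann--Roch and $g\leq r\kappa$. In case (II), note that $E$ and $\RR$ are the zero divisors of polynomials in $x$ of degrees $\eta p$ and $\kappa$.

For positive integers $t$ and $B<p$, define the space of lacunary functions
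$$W=\Big\{\sum_{i<t}x^{pi}w^{(i)}\ :\ w^{(i)}\in\cA(B)\Big\}.$$
In the basis \eqref{basis} of $\OO$, the elements of $L(BH)$ have coordinates of degree less than $p$. So the $w^{(i)}$ are determined by their sum, and $\dim W=t\dim\cA(B)$. We shall see that $W$ has no unexpected element vanishing on a multiple of $\RR$. The next lemma is a version on curves of the Wronskian argument in \cite[Theorem 17]{GK}. It is valid for $r=1$ as well.

\begin{lem}\label{wronskian}
Let $D=\sum n_QQ$ be an effective divisor supported on finite points, with all $n_Q\leq\mu$. Suppose that $w=\sum_{i<t}x^{pi}w^{(i)}$, with $w^{(i)}\in L(BH)$, is nonzero and vanishes on $D$. Then
$$\deg D\leq(1+\mu/p)\,t(rB+tg)+t\,\#\mathrm{Supp}\,D+\mu tr.$$
\end{lem}

\begin{proof}
Choose among the $w^{(i)}$ a basis $y_1,\ldots,y_\sigma$ of their span over $K^p$. Write $w=\sum\xi_jy_j$ with $\xi_j\in K^p$, numbered so that $\xi_1\neq0$. The Wronskian $\Omega=\Wr(y_1,\ldots,y_\sigma)$ is nonzero, since the $y_j$ are independent over the constants. It is a global section of $\OO_X(\sigma BH)\otimes\omega_X^{\binom\sigma2}$, so it has at most $Z=t(rB+tg)$ zeros. Also
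$$\xi_1\Omega=\Wr(w,y_2,\ldots,y_\sigma)=\sum_{i<t}x^{pi}\,\Wr(w^{(i)},y_2,\ldots,y_\sigma)$$
is a nonzero global section of the same bundle twisted by $ptH$. It therefore has at most $Z+ptr$ zeros. Looking at the first column, we see that it vanishes to order at least $n_Q-t$ at $Q$.

If $\xi_1$ does not vanish at $Q$, then $\Omega$ itself has order at least $n_Q-t$ there. Such points contribute at most $Z+t\,\#\mathrm{Supp}\,D$ to $\deg D$. If $\xi_1$ vanishes at $Q$, it does so to order at least $p$. There are at most $(Z+ptr)/p$ such finite points, and each contributes at most $\mu$.
\end{proof}

\begin{prop}\label{injective}
Let $m\geq1$ and $\mu=mp^{1/3}$, and suppose that
\begin{equation}\label{H1}
m\kappa>t\big((1+\mu/p)(B+t\kappa)+\kappa+\mu\big).
\end{equation}
Then no nonzero element of $W$ vanishes on $m\RR$.
\end{prop}

\begin{proof}
If all ramification indices are at most $p^{1/3}$, apply Lemma \ref{wronskian} to $D=m\RR$ and use \eqref{hurwitz}.

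If $\pi$ is Galois, then $\RR$ is the zero divisor of a square-free polynomial $f(x)$ of degree $\kappa$. An element of $W$ vanishing on $m\RR$ lies in $f^m\OO$. Each of its coordinates in the basis \eqref{basis} of $\OO$ is then divisible by $f^m$, and has the form $\sum_{i<t}x^{pi}w^{(i)}$ with $\deg w^{(i)}\leq B$. Lemma \ref{wronskian}, applied on $\PP^1$, shows that these coordinates are zero.
\end{proof}

\section{An upper bound from the ramification points}

Fix positive integers $J,m$ with $4(J+m)\leq p$. For $q\in M$, let
$$\cN(q)=\Big\{(w_j)_{0\leq j<J}\in W^J\ :\ \sum_j\partial^j(qw_j\psi)=0\text{ for all }\psi\in k[x]_{<m}\Big\}.$$
In this section we show that $\cN(q)$ is small. The first step isolates the leading coefficient.

\begin{lem}\label{leading}
Let $q_0,\ldots,q_R\in K$, and suppose that $\sum_j\partial^j(q_j\psi)=0$ for all $\psi\in k[x]_{<m}$. Then $\partial^Rq_R$ is a $k$-linear combination of the $\partial^jq_j$ with $j\leq R-m$.
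\end{lem}

\begin{proof}
By the Leibniz rule, the coefficient of $\partial^l\psi$ in the sum is $\sum_j\binom jl\partial^{j-l}q_j$. Taking $\psi=1,x,\ldots,x^{m-1}$ in turn, we find that it vanishes for $l<m$. Applying $\partial^l$ gives
$$\sum_j\binom jl\partial^jq_j=0\qquad(0\leq l<m).$$
As $m\leq p$, it follows that $\sum_jY(j)\,\partial^jq_j=0$ for every polynomial $Y$ over $\Fp$ of degree less than $m$. Take $Y(j)=\prod_{i=1}^{m-1}(j-R+i)$. It vanishes for $R-m<j<R$, and $Y(R)=(m-1)!\neq0$.
\end{proof}

\begin{prop}\label{upper}
Assume \eqref{H1}, and let $q\in M(pn)$ be nonzero, where $n\geq1$. Then $\dim\cN(q)\leq J\Delta$, where
$$\Delta=\begin{cases}mr\kappa\left(\frac12+\frac{J+m}p\right)&\text{in case (I)},\\ 4nm&\text{in case (II)}.\end{cases}$$
\end{prop}

\begin{proof}
Fix $R<J$, and let $W_R$ be the space of all $w_R$ that occur in an element of $\cN(q)$ with $w_j=0$ for $j>R$. It suffices to show that $\dim W_R\leq\Delta$.

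Let $Q\in\Sigma$, write $e=e_Q$, and let $\nu$ be the order of $q$ at $Q$. For $w\in W_R$, Lemma \ref{leading} shows that $\partial^R(qw)$ has order at least $\nu+me-Re$ at $Q$. By \eqref{local},
$$\partial^R\tau^i=e^{-R}\prod_{l=0}^{R-1}(i-le)\cdot\tau^{i-Re}.$$
Call an integer $i\in[\nu,\nu+me)$ exceptional if $i\equiv le\pmod p$ for some $0\leq l<R$. Then, modulo $\tau^{\nu+me}$, the expansion of $qw$ involves only exceptional exponents. This truncated expansion determines $w$ modulo $\tau^{me}$. By Proposition \ref{injective}, $w$ is determined by these data as $Q$ runs through $\Sigma$. So $\dim W_R$ is at most the total number of exceptional exponents that can occur.

In case (I), write an exceptional exponent as $i=le+bp$. Then $bp$ lies in the interval $(\nu-Je,\nu+me)$, which leaves at most $1+(J+m)e/p$ values of $b$. Each of them fixes $i$ modulo $e$, and so accounts for at most $m$ exponents. Summing over $Q$ and using \eqref{hurwitz} gives the bound.

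In case (II) we have $e=2$, and $qw$ involves only odd positive powers of $\tau$. So at most $m$ exponents occur at each $Q$. If $\nu\leq p/2$, none of them is exceptional, because $i-2l$ is odd and $|i-2l|<p$. Since $q$ has at most $2pn$ zeros, there are at most $4n$ points with $\nu>p/2$.
\end{proof}

\section{A lower bound from the rational points}

We now choose $q$ so that $\cN(q)$ has small codimension in $W^J$. Let $h$ and $A$ be positive integers, put $n=2h$ and $A'=A+B+t$, and assume that
\begin{gather}
A\geq2\eta p+2(n+1)\kappa+2,\label{H2}\\
A'<p,\qquad J+n\leq p,\qquad B+m+n\leq p,\qquad J\kappa<p(h-t).\label{H3}
\end{gather}
Put $U=M\cap L(AH-E-n\RR)$. We first construct a function with poles only on $S$ and with a zero of high order along $H$.

\begin{lem}\label{auxiliary}
There are $u_0,\ldots,u_{n-1}\in U$ such that
$$G=\sum_{i<n}\partial^i(u_i/s)$$
is nonzero, $G\in L(nS-phH)$, and $s^nG\in M(pn)$.
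\end{lem}

\begin{proof}
For $u\in U$ and $j<n$ we have $\partial^ju\in M(A)$. Since $\partial^j(1/s)=j!/s^{j+1}$, the Leibniz rule gives
$$G=\sum_{l=1}^nv_ls^{-l},$$
with $v_l\in M(A)$ depending linearly on the $u_i$. By \eqref{dims} and \eqref{H2},
$$n\dim U\geq h\rho(A+2)>h\dim M(A).$$
So we can choose the $u_i$, not all zero, with $v_1=\cdots=v_h=0$. As $A<p$, the function $G$ then vanishes on $phH$, and $s^nG\in M(pn)$.

Each $u_i/s$ lies in $L((A-p)H+S-n\RR)$. Hence $G$ has poles only on $S$, of order at most $n$. Let $i$ be the largest index with $u_i\neq0$. Since $L((A-p)H)=0$, the function $u_i/s$ has a simple pole at some point of $S$. There $G$ has a pole of order $i+1$, because $i<p$. So $G\neq0$.
\end{proof}

\begin{prop}\label{lower}
For $q=s^nG$, the codimension of $\cN(q)$ in $W^J$ is at most
$$n\rho(A'+1)(\kappa+m+n+h).$$
\end{prop}

\begin{proof}
For $(w_j)\in W^J$, consider the operator
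$$\cP\phi=\sum_{j<J}\partial^j(Gw_j\phi).$$
Let $\phi\in k[x]$ have degree less than $m+n$, and write $\phi^{(l)}=\partial^l\phi$. The poles of $\cP\phi$ lie on $S$ and $\Sigma$. Since $B+m+n\leq p$, each $Gw_j\phi$ vanishes on $p(h-t)H$. Therefore
\begin{equation}\label{poles}
\cP\phi\in L\big((J+n)S+J\RR-p(h-t)H\big).
\end{equation}
We shall cancel the poles on $S$ by a function that is regular on $\Sigma$.

\emph{Step 1: the polar part on $S$.} We use the identity
$$w\,\partial^iv=\sum_{l}(-1)^l\binom il\partial^{i-l}(v\,\partial^lw),$$
with $v=u_i/s$ and $w=w_j\phi$. It gives
$$\cP\phi=\sum_{j<J+n}\ \sum_{l<n}\partial^j\big(\tilde u_{j,l}\,\phi^{(l)}/s\big),$$
where each $\tilde u_{j,l}$ is a fixed linear combination of the products $u_i\,\partial^bw_{j'}$ with $b<n$. In particular it does not depend on $\phi$.

If $w=\sum_{a<t}x^{pa}w^{(a)}\in W$, then $u_i\,\partial^bw=\sum_ax^{pa}u_i\,\partial^bw^{(a)}$. Here $u_i\,\partial^bw^{(a)}$ lies in $M\cap L((A+B)H-E)$, because $u_i$ vanishes on $E+n\RR$. Replacing $x^{pa}$ by $x^a$ does not change values on $S$. In this way we obtain functions
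$$u_{j,l}\in M\cap L(A'H-E),$$
linear in $(w_j)$, which agree with $\tilde u_{j,l}$ at all points of $S$.

\emph{Step 2: passing to $p$-th powers.} Put
$$\Theta_l=\sum_{j<J+n}\partial^j\big(u_{j,l}^F/s\big)=\sum_{j<J+n}j!\,u_{j,l}^F\,s^{-j-1}.$$
Since $u_{j,l}^F$ vanishes on $pE$ and $J+n\leq p$, the finite poles of $\Theta_l$ all lie on $S$. The function $(u_{j,l}\phi^{(l)})^F-\tilde u_{j,l}\phi^{(l)}$ vanishes on $S$, where $s$ has simple zeros. Dividing by $s$ and differentiating, we see that
$$\cP\phi-\sum_{l<n}\phi^{(l)}(x^p)\,\Theta_l$$
is regular on $S$.

\emph{Step 3: the linear conditions.} By \eqref{basis}, an element of $M(A')$ is $u=\sum_iz_ig_i(x)$ with $\deg g_i\leq A'$. Then $u^F=\sum_iz_i^Fg_i(x+s)$. Expanding in powers of $x$ and $s$, we can write
$$\Theta_l=\sum_{i=1}^\rho\ \sum_{a=0}^{A'}z_i^F\,x^a\,\beta_{i,a,l}(s),$$
where the Laurent polynomials $\beta_{i,a,l}$ depend linearly on $(w_j)$. Let $\Theta'_l$ be obtained by deleting all nonnegative powers of $s$ from the $\beta_{i,a,l}$. Then $\Theta'_l-\Theta_l\in\OO$.

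We now require the coefficient of $s^{-b}$ in $\beta_{i,a,l}$ to vanish for
$$1\leq b\leq d_i+m+n+h.$$
By \eqref{basis}, this amounts to at most $n\rho(A'+1)(\kappa+m+n+h)$ linear conditions on $(w_j)$. It remains to show that they force $(w_j)\in\cN(q)$.

\emph{Step 4: conclusion.} We have $z_i^F\in L(pd_iH)$ and $A'<p$. So under these conditions $\Theta'_l$ vanishes on $p(m+n+h)H$, and $\phi^{(l)}(x^p)\Theta'_l$ vanishes on $phH$. Together with \eqref{poles} and Step 2, this gives
$$\cP\phi-\sum_{l<n}\phi^{(l)}(x^p)\,\Theta'_l\in L\big(J\RR-p(h-t)H\big).$$
The divisor on the right has negative degree, by \eqref{H3}. Hence
$$\cP\phi=\sum_{l<n}\phi^{(l)}(x^p)\,\Theta'_l\qquad\text{whenever }\deg\phi<m+n.$$
Let $\psi\in k[x]_{<m}$. The operator $\cP$ commutes with multiplication by $x^p$. So we may expand $s^n=(x^p-x)^n$ and apply the last identity to $\phi=x^a\psi$ for $0\leq a\leq n$. We get
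$$\cP(s^n\psi)=\sum_{l<n}\Theta'_l\cdot\frac{d^l}{dT^l}\Big((x^p-T)^n\psi(T)\Big)\Big|_{T=x^p}=0.$$
This says that $(w_j)\in\cN(q)$.
\end{proof}

\section{Proof of the main estimates}

It remains to choose the parameters and compare the two bounds.

\begin{prop}\label{eta}
Suppose that $\kappa\geq\sqrt p/8$, and put $\theta=\kappa^{1/4}p^{-1/6}$. Then, in each of the cases (I) and (II),
$$\eta\geq\lambda/4-O(\theta).$$
\end{prop}

\begin{proof}
We may assume that $\eta\leq1/4$ and that $\theta$ is smaller than a suitable absolute constant. We have $\kappa=\theta^4p^{2/3}$, and the hypothesis gives $p^{1/3}\geq\theta^{-8}/64$. Put
$$B=\lfloor\theta p\rfloor,\quad m=\lceil\kappa/\theta\rceil,\quad t=\lfloor(1-\theta)m\kappa/B\rfloor,\quad h=\lceil t/\theta\rceil,\quad n=2h.$$
Let $J$ be the largest integer with $J\kappa<p(h-t)$, and let $A$ be the least integer satisfying \eqref{H2}. Then
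$$m\asymp\theta^3p^{2/3},\qquad t\asymp\theta^6p^{1/3}\gg\theta^{-2},\qquad n\asymp\theta^5p^{1/3},\qquad J\asymp\theta p^{2/3}.$$
In particular $n\kappa=O(\theta^9p)$, so that
$$A'+1=(2\eta+O(\theta))p.$$
Thus \eqref{H3} holds, and $4(J+m)\leq p$. Each of $t\kappa$, $\kappa$ and $\mu=mp^{1/3}$ is $O(\theta^3p)$. So the right side of \eqref{H1} is $tB(1+O(\theta^2))$. Since $tB\leq(1-\theta)m\kappa$, condition \eqref{H1} holds too.

Propositions \ref{upper} and \ref{lower}, applied to the same function $q=s^nG$, now give
\begin{equation}\label{compare}
J(\dim W-\Delta)\leq2h\rho\,(A'+1)(\kappa+m+n+h).
\end{equation}
By \eqref{dims},
$$\dim W\geq t\rho(B-\kappa)\geq(1-O(\theta))\rho m\kappa.$$
In both cases $\Delta\leq(1-\lambda+O(\theta))\rho m\kappa$; in case (II) this is because $n=O(\theta\kappa)$. Finally,
$$J\kappa\geq p(h-t)-\kappa\geq(1-2\theta)ph,\qquad\kappa+n+h=O(\theta m).$$
Dividing \eqref{compare} by $ph\rho m$, we obtain $\lambda-O(\theta)\leq4\eta+O(\theta)$.
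\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g\leq r\sqrt p/16$, the Weil bound gives
$$N(X)\leq p+1+rp/8\leq\tfrac78rp.$$
Otherwise \eqref{hurwitz} shows that $\kappa\geq\sqrt p/8$ and $\kappa=O(g/r)$. So $\theta rp=O(r^{3/4}g^{1/4}p^{5/6})$. By the trivial bound we may assume that $\theta\leq1$. Case (I) of Proposition \ref{eta} then gives
$$N(X)\leq\#S+\#\Sigma+r\leq(1-\eta)rp+r\kappa/2+r\leq\big(\tfrac78+O(\theta)\big)rp.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{legendre}]
We may assume that $d\leq p^{2/3}$. Removing square factors changes $T(f)$ by at most $d\leq d^{1/4}p^{5/6}$, so we may take $f$ square-free. By the Weil bound we may also assume that $d\geq\sqrt p/8$.

For the curve $y^2=f(x)$, the number of $a\in\Fp$ such that $f(a)$ is a nonzero square is $\#S/2=(1-\eta)p$. By case (II) of Proposition \ref{eta}, this is at most $\frac34p+O(d^{1/4}p^{5/6})$. Multiplying $f$ by a nonsquare, we get the same bound for the number of nonsquare values. As $f$ has at most $d$ roots, the theorem follows.
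\end{proof}

\section{Applications to the splitting of primes}

The Weil bound shows that a nontrivial tame, geometrically connected Galois cover of the line has a nonsplit rational point if the number of branch points is at most a small multiple of $\sqrt p$. Theorem \ref{main} extends this range, whatever the group.

\begin{cor}\label{split}
There is an absolute constant $c>0$ with the following property. Let $X\to\PP^1$ be a tame Galois cover over $\Fp$ of degree at least $2$, with $X$ geometrically connected, and with at most $cp^{2/3}$ geometric branch points. Then at most $0.9p$ points of $\PP^1(\Fp)$ split completely in $X$.
\end{cor}

\begin{proof}
If there are $b$ branch points, the Hurwitz formula gives $g\leq rb/2$. The number of completely split points is at most $N(X)/r$, and by Theorem \ref{main} this is at most $(\frac78+Cc^{1/4})p$.
\end{proof}

\begin{cor}\label{generators}
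There is an absolute constant $c>0$ with the following property. Let $f\in\Fp[x]$ be square-free of degree $1\leq d\leq cp^{2/3}$. Let $I\subseteq\Fp$ have more than $0.9p$ elements and contain no root of $f$. Then the classes of $x-a$, for $a\in I$, generate $(\Fp[x]/f)^\star$.
\end{cor}

\begin{proof}
We use the cyclotomic function field of conductor $f$ \cite[Chapter 12]{Ro}. It is an abelian extension of $\Fp(x)$ with constant field $\Fp$ and Galois group $(\Fp[x]/f)^\star$. It is unramified outside $f$ and $\infty$, and the Frobenius element at a monic prime not dividing $f$ is the class of that prime. It is tame, since its degree is prime to $p$.

Suppose that the given classes generate a proper subgroup. Its fixed field defines a nontrivial cover with at most $d+1$ branch points, in which every $a\in I$ splits completely. This contradicts Corollary \ref{split} if $c$ is small enough.
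\end{proof}

Taking for $f$ the minimal polynomial of $\alpha$ gives the statement about $\alpha+\Fp$ made in the introduction.

\end{document}
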